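# The storage capacity of the Hebbian sequence memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** A network of $N$ binary neurons can store a cyclic sequence of $\alpha N$ random patterns through the asymmetric Hebb rule. Statistical physics predicts that the sequence is recalled up to a critical load $\alpha_c(\beta)$, which tends to about $0.269$ as the noise level $1/\beta$ vanishes. This prediction is derived for a fixed number of updates, whereas reciting the sequence once takes $\alpha N$ of them. We prove it at every positive noise level. Below $\alpha_c(\beta)$, with at most finitely many exceptional loads, the network recites the whole cycle repeatedly for a time exponential in $N$. Above $\alpha_c(\beta)$, it loses the sequence after boundedly many steps and does not recover it within an exponential time. Both statements follow from a state evolution that holds uniformly over exponentially many steps. The proof reduces this to the stability of a deterministic iteration for the mean local fields.

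## 1 Introduction

An associative memory stores patterns in the couplings of a network and retrieves them by running its dynamics. When each pattern is coupled to its successor rather than to itself, the network stores a temporal sequence. This rule goes back to Amari [Ama72], also appears in Hopfield's paper [Hop82], and remains the baseline for models of sequence memory [CZKP23]. Its couplings are not symmetric, so there is no energy function and equilibrium methods do not apply.

The basic question is how long a sequence $N$ neurons can store. An approximate theory gave the answer $0.27N$ [Ama88]. Düring, Coolen and Sherrington [DCS98] derived the phase diagram by path integrals and found $0.269N$ at zero noise, about twice the value for static patterns. They assume that a single pattern is condensed at each step, and they keep the number of steps fixed as $N\to\infty$. Even if made rigorous, such a computation would cover only a vanishing fraction of the sequence. Over a full cycle the state becomes a complicated function of all the patterns, and a single bad stretch could destroy recall.

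**Contributions.** Our main result (Theorem 1) is that the overlaps of the state with all the patterns follow the predicted two-dimensional recursion up to time $e^{cN}$, whenever this recursion converges to a linearly stable fixed point. The patterns are random signs, and no condensation ansatz is made. We deduce the phase diagram of [DCS98] for recall of the entire sequence (Theorem 3). In particular, there is an explicit $\alpha_*\approx0.269$ such that, at all sufficiently small positive noise levels, a given load below $\alpha_*$ is recalled and a given load above $\alpha_*$ is not.

Two cases remain open. We do not treat the exactly noiseless dynamics. At a fixed noise level we also exclude finitely many loads, at which the fixed point is degenerate.

**Related work.** The recursion we study is the one obtained in [KO02], and it also describes feed-forward networks with independent layers [DKM89]. Path-integral analyses have recently been extended to higher-order interactions [MSM26] and to more general stored attractors [AD26]. None of these works gives a proof for the recurrent network. Worst-case estimates of the kind introduced by Newman [New88] for static patterns hold for all times, but do not give sharp constants. We know of no earlier proof of the sharp capacity for sequences.

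Rigorous state evolutions are usually proved by Gaussian conditioning [Bol14, BM11]. They extend to slowly growing numbers of steps [RV18], and in some problems to $N/\mathrm{polylog}\,N$ steps [LW22], which is less than one cycle. Fixed-time results for nearly deterministic matrices appear in [DLS23, WZF24].

We borrow several techniques. From [JM13, GB23] we take the stacking of coupled iterations as the columns of one matrix-valued iteration, and the embedding of a rectangular matrix in a symmetric one. Our mean iteration is the analogue of the site-wise equations of Mézard and Sakellariou [MS11] for i.i.d. couplings. We justify it by Stein's method on Gaussian space [Cha09, NP12]. The random matrix estimates use convex concentration as in [MS12] and the strong convergence theorem of [FSW21].

**Outline of the paper.** Section 2 defines the network. Section 3 states the main theorem and reduces it to a stability property. Section 4 derives the capacity, and Section 5 lists open problems. The auxiliary results are proved in the appendices.

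**Notations.** For $x,y\in(\mathbb R^q)^N$ we use the normalized quantities $\langle x,y\rangle=N^{-1}\sum_i x_i\cdot y_i$ and $\|x\|^2=\langle x,x\rangle$. We write $\operatorname{avg}=N^{-1}\sum_i$ and $\operatorname{tr}=N^{-1}\operatorname{Tr}$. The Euclidean norm is $|\cdot|$, and $W_2$ is the Wasserstein distance. Scalar functions act entrywise. In matrix products, time increases from right to left. The variables $Z,Z'$ are standard Gaussian and $\zeta$ is a uniform sign, all independent.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $e^{-cN}$ for some $c>0$ and all large $N$. We write $X\simeq Y$ if, for each $\varepsilon>0$, the distance between $X$ and $Y$ is at most $\varepsilon$ w.o.p. Constants $C$ and $\theta\in(0,1)$ may change from line to line. In Section 3.3 and Appendix B they depend only on $\alpha$, $\beta$ and the fixed point under study.

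## 2 The sequence-processing network

**Dynamics.** The patterns $\xi^\mu\in\{\pm1\}^N$, $\mu\in\mathbb Z/P\mathbb Z$, are the rows of a matrix $\Xi$. With $S$ the cyclic shift, the couplings are
$$J=\frac1N\sum_\mu\xi^{\mu+1}(\xi^\mu)^\top=\frac1N\,\Xi^\top S\,\Xi .\tag{1}$$
All neurons are updated in parallel by the Glauber rule
$$x_i^{t+1}=\operatorname{sign}\big(\tanh(\beta(Jx^t)_i)-V_i^t\big),\tag{2}$$
where the thresholds $V_i^t$ are independent and uniform on $[-1,1]$.

**Mean-field description.** For $w\ge0$ let $\psi_w(x)=\mathbb E\tanh(\beta(x+\sqrt wZ))$. This function is odd, satisfies $0<\psi_w'\le\beta$, and has bounded derivatives of all orders in $(x,w)$. Integration by parts gives
$$\sqrt w\,\psi_w'(x)=\mathbb E\big[Z\tanh(\beta(x+\sqrt wZ))\big]<1.\tag{3}$$

**Definition 1 (state evolution iterates).** Given $m_0\in[0,1]$, set $\tau_0=\alpha$ and
$$m_{t+1}=\psi_{\tau_t}(m_t),\qquad \tau_{t+1}=\alpha+\tau_t\,\psi_{\tau_t}'(m_t)^2 .\tag{4}$$

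Here $m_t$ is the predicted overlap with $\xi^t$, and $\tau_t$ is the variance of the crosstalk from the other patterns. The fixed point equations of (4) are equations (45)–(47) of [DCS98].

**Definition 2 (mean iteration).** On $\mathbb R^N\times[0,\alpha+1]$, with distance $\operatorname{dist}((f,w),(f',w'))=\|f-f'\|+|w-w'|$, let
$$\mathcal T(f,w)=\Big(J\psi_w(f),\ \ \alpha\big(1-\|\psi_w(f)\|^2\big)+w\big(\operatorname{avg}\psi_w'(f_i)\big)^2\Big).\tag{5}$$

By (3), $\mathcal T$ maps this space to itself. It is Lipschitz, with a constant controlled by $\|J\|_{op}$. We will see that, for fixed patterns, $\mathcal T^t(Jx^0,0)$ gives the mean and the variance of the field $Jx^t$.

## 3 State evolution over exponentially long times

### 3.1 Main theorem

**Assumptions.**

- **(A1)** The entries of $\Xi$ are independent uniform signs, and $P/N\to\alpha\in(0,\infty)$.
- **(A2)** The inverse noise level $\beta\in(0,\infty)$ is fixed.
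- **(A3)** The state $x^0$ is obtained by flipping each entry of $\xi^0$ independently with probability $(1-m_0)/2$.
- **(A4)** The iterates (4) converge to a fixed point $(m,\tau)$ at which the Jacobian of (4) has spectral radius less than $1$.

**Theorem 1.** *Assume (A1)–(A4). For every $\varepsilon>0$ there is $c>0$ such that, for large $N$, with probability at least $1-e^{-cN}$,*
$$\max_{0\le t\le e^{cN}}\ \max_\mu\ \big|\langle\xi^\mu,x^t\rangle-m_t\,\mathbf 1_{\mu\equiv t\ (\mathrm{mod}\ P)}\big|\le\varepsilon .$$

### 3.2 State evolution for a deterministic matrix

We will restart the network from states that depend on $J$ in an unknown way. We therefore need a state evolution in which the matrix and the initial state are both deterministic. Put $K=(2+\sqrt\alpha)^2$.

**Definition 3 (regular matrices).** A sequence of $N\times N$ matrices $A$, along some sequence $N\to\infty$, is *regular* if $\|A\|_{op}\le K$ and, for all $a\ge1$ and $b\ge0$,
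$$\begin{aligned}&\operatorname{tr}\big(E\,AD_1A\cdots D_{a-1}A\,E'\,A^\top D'_{b-1}A^\top\cdots D'_1A^\top\big)\\&\qquad=\mathbf 1_{a=b}\ \alpha\operatorname{tr}E\,\operatorname{tr}E'\prod_{j=1}^{a-1}\big(\alpha\operatorname{tr}(D_jD_j')+\operatorname{tr}D_j\operatorname{tr}D_j'\big)+o(1),\end{aligned}\tag{6}$$
uniformly over diagonal matrices $E,E',D_j,D_j'$ with entries in $[-1,1]$. For $b=0$ the word ends at $E'$.

For a fixed, possibly empty, interval $W$ of labels, let $J_W$ be the sum (1) without the terms in which $\mu\in W$ or $\mu+1\in W$. It is independent of the patterns labelled by $W$.

**Lemma 1.** *W.o.p., $\|\Xi\|_{op}^2\le KN$, and hence $\|J_W\|_{op}\le K$. For $A=J_W$ and fixed $a,b$, the supremum of the error in (6) is $\simeq0$.*

Let $\omega_1,\dots,\omega_N$ be independent standard Gaussian vectors of a fixed dimension. For a family of functions $g_i$, write $g(y,\omega)=(g_i(y_i,\omega_i))_{i\le N}$. A *smooth iteration* is a recursion
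$$y^{t+1}=A\,g^t(y^t,\omega)\in(\mathbb R^q)^N,$$
where $y^0$ is deterministic, $\|y^0\|$ and $\|g^t(0,0)\|$ are bounded, and the $g_i^t$ have first and second derivatives bounded uniformly in $i$ and $N$.

**Definition 4 (profiles and tame families).** Let $f\in(\mathbb R^q)^N$ and a $q\times q$ covariance matrix $\Sigma$ be deterministic, with bounded norms. A random $y$ has *profile* $(f,\Sigma)$ if, for each $\varepsilon>0$, some iterate $y'$ of a smooth iteration satisfies $\|y-y'\|\le\varepsilon$ w.o.p. and, for large $N$,
$$\|\mathbb Ey'-f\|\le\varepsilon,\qquad|\operatorname{avg}\operatorname{Cov}(y_i')-\Sigma|\le\varepsilon .$$
Its *Gaussian model* is $Y_i=f_i+\Sigma^{1/2}Z$, with $Z\in\mathbb R^q$ independent of $\omega_i$.

A family $g$ is *tame* if, for each $\varepsilon>0$, there are uniformly Lipschitz families $h$ and $e$ such that $\|h(0,0)\|$ is bounded, $|g_i-h_i|\le e_i$, and $\limsup_N\operatorname{avg}\mathbb E\,e_i(Y_i,\omega_i)^2\le\varepsilon$.

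**Theorem 2.** *Let $A$ be regular, let $y$ have profile $(f,\Sigma)$, and let $g$ be tame. Write $G_i=g_i(Y_i,\omega_i)$ and $\Lambda=\operatorname{avg}\mathbb E[G_iZ^\top]$. Then:*

*(a) $\|g(y,\omega)\|^2\simeq\operatorname{avg}\mathbb E|G_i|^2$.*

*(b) $A\,g(y,\omega)$ has profile $\big(A\,\mathbb EG,\ \ \alpha\operatorname{avg}\operatorname{Cov}(G_i)+\Lambda\Lambda^\top\big)$.*

**Remarks on the use of Theorem 2.** By polarization, (a) also gives inner products of tame families, including inner products with deterministic vectors.

We realize random signs and thresholds as functions of coordinates of $\omega_i$. Bounded Lipschitz functions of $y_i$ and of these signs are tame, and so is the update (2). To see this, replace each sign function by a linear interpolation on $[-\delta,\delta]$. The error is bounded by a Lipschitz bump function whose second moment is $O(\delta)$.

The theorem holds for all regular sequences and all sequences of bounded deterministic data. Consequently, a conclusion at a given accuracy needs only finitely many of the conditions (6), to finite accuracy, and its exponential rate is uniform in the data. Otherwise a diagonal extraction would produce a counterexample. By Lemma 1 we may thus apply the theorem to $J_W$, conditionally on the patterns outside $W$.

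### 3.3 Reduction to the stability of the mean iteration

Let $U=\psi_\tau'(m)$. From $\alpha=\tau(1-U^2)$ and (3) we get $\alpha U^2<1-U^2$, that is,
$$U^2(1+\alpha)<1.\tag{7}$$
For $|c|\le\tau$, let $G,G'$ be centered Gaussians with variances $\tau$ and covariance $c$, and set
$$H(c)=\alpha\,\mathbb E\big[\tanh(\beta(m+G))\tanh(\beta(m+G'))\big]+U^2c .$$
By Hermite expansion, $H$ is a power series with nonnegative coefficients. Also $H(0)=\alpha m^2$ and $H(\tau)<\tau$. So $H$ has a fixed point $s^2\in[0,\tau)$, with $s=0$ if $m=0$ and $s>0$ otherwise. Comparing difference quotients with that over $[s^2,\tau]$ gives
$$|H(c)-s^2|\le\theta\,|c-s^2|\qquad(|c|\le\tau).\tag{8}$$
Put $v=\tau-s^2$ and $\psi=\psi_v$. Then
$$s^2=\alpha\,\mathbb E\psi(m\zeta+sZ)^2+U^2s^2,\qquad H'(s^2)=\alpha\,\mathbb E\psi'(m\zeta+sZ)^2+U^2<1.\tag{9}$$

**Reference points.** Given $k\ge1$, define for each label $\mu$
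$$F^\mu_{-k}=m\xi^{\mu-k+1}+\frac{s}{\sqrt\alpha}\big(J\xi^{\mu-k}-\xi^{\mu-k+1}\big),\qquad F^\mu_{t+1}=J\psi(F_t^\mu),\qquad R^\mu=(F_0^\mu,v).$$
For $W=[-n,n]$ define also
$$z_{-k}=\frac s{\sqrt\alpha}J_W\xi^{-k},\qquad z_{t+1}=J_W\,\psi(m\xi^{t+1}+z_t).\tag{10}$$

**Lemma 2.** *Fix $k\ge1$, $t\ge0$ and $n>k+t+1$.*

*(a) Given the patterns outside $W$, $z_t$ has profile $(0,s^2)$. We have $F_t^0\simeq m\xi^{t+1}+z_t$ and $\mathcal T^tR^0\simeq(F_t^0,v)$. The empirical law of $F_0^0$ is $\simeq$ the law of $m\zeta+sZ$ in $W_2$, and $\max_\mu|\langle\xi^\mu,\psi(F_0^0)\rangle-m\mathbf 1_{\mu=1}|\simeq0$.*

*(b) W.o.p., $\|F_t^0-F_0^t\|\le C\theta^k$.*

*(c) We have $\max_\mu|\langle\xi^\mu,x^t\rangle-m_t\mathbf 1_{\mu=t}|\simeq0$. If $t$ is large enough given $k$, then w.o.p. $\operatorname{dist}(\mathcal T^t(Jx^0,0),R^t)\le C\theta^k$.*

*Proof.* Apply Theorem 2 to $J_W$. The noise consists of the patterns in $W$, the initial flips and the thresholds. Call a field at time $j$ *standard*, with parameters $(b,\sigma^2)$, if it is $\simeq b\xi^{j+1}+y$ for some $y$ of profile $(0,\sigma^2)$. The fields $Jx^0$ and $F^0_{-k}$ are standard, with parameters $(m_0,\alpha)$ and $(m,s^2)$.

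Let $a$ be obtained from a standard field by applying $\psi_w$, or by the update (2), in which case we put $w=0$. We may replace the field by $b\xi^{j+1}+y$. For (2) this is justified because only $O(\delta N)$ sites lie within $\delta$ of their threshold, w.o.p.

In the Gaussian model, $a_i$ is centered and independent of $\xi_i^\mu$ for $\mu\in W\setminus\{j+1\}$. Hence $\langle\xi^\mu,a\rangle\simeq0$ uniformly over all $\mu\ne j+1$, while $\langle\xi^{j+1},a\rangle\simeq\psi_{w+\sigma^2}(b)$. So
$$Ja\simeq\psi_{w+\sigma^2}(b)\,\xi^{j+2}+J_Wa$$
is again standard. For the update (2) the new variance is $\alpha+\sigma^2\psi'_{\sigma^2}(b)^2$. This proves the first claim of (c).

Now stack two standard fields as columns, and let $(G,G')$ be their Gaussian parts, with covariance $c$. After applying $\psi_w$ and $\psi_{w'}$ and multiplying by $J$, the covariance becomes
$$\alpha\,\mathbb E\big[\psi_w(b\zeta+G)\,\psi_{w'}(b'\zeta+G')\big]+c\,\psi'_{w+\sigma^2}(b)\,\psi'_{w'+\sigma'^2}(b').$$
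This is a continuous function of $c,b,b'$ and the total variances $w+\sigma^2$, $w'+\sigma'^2$. It equals $H(c)$ when $b=b'=m$ and both total variances are $\tau$. Taking the two fields equal gives the recursion for variances, and (a) follows from $H(s^2)=s^2$.

The covariance of the two sequences in (b) evolves by $H$ during the last $k$ steps, so (8) gives (b). Finally, $\mathcal T^j(Jx^0,0)$ has amplitude $m_j$ and total variance $\tau_j$, which converge to $m$ and $\tau$. By (8) its variance tends to $s^2$ as $j\to\infty$. For large $t$, its covariance with $F_0^t$ at time $t$ is within $C\theta^k$ of $s^2$. This completes (c). ∎

By cyclic symmetry and a union bound, (a) and (b) hold at all labels simultaneously. The next result, proved in Appendix B, is the core of the argument.

**Proposition 1.** *There is $\eta>0$ such that the following holds for every $\varepsilon>0$ and every sufficiently large $k$. W.o.p., for all $\mu$, all $p$ with $\operatorname{dist}(p,R^\mu)\le\eta$, and all $t\ge0$,*
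$$\operatorname{dist}(\mathcal T^tp,R^{\mu+t})\le C\theta^t+\varepsilon .$$

*Proof of Theorem 1.* Let $\varepsilon$ be small. Take $k$ as in Proposition 1, with $C\theta^k\le\varepsilon$. Then take $T$ so large that $C\theta^T\le\varepsilon$, that Lemma 2(c) applies at time $T$, and that $|m_t-m|\le\varepsilon$ for $t\ge T$. Call $x\in\{\pm1\}^N$ *safe at $\mu$* if
$$\operatorname{dist}\big(\mathcal T^T(Jx,0),R^{\mu+T}\big)\le\eta .$$
By Lemma 2(c), w.o.p. $x^0$ is safe at $0$ and the conclusion of the theorem holds for $t\le2T$.

Fix patterns for which Lemma 1, Lemma 2(a) and Proposition 1 hold to sufficient accuracy. Let $x$ be any state that is safe at $\mu$, and put $(f_t,w_t)=\mathcal T^t(Jx,0)$. Then
$$\operatorname{dist}\big((f_t,w_t),R^{\mu+t}\big)\le2\varepsilon\qquad(t\ge2T).\tag{11}$$
Run (2) from $x$, and apply Theorem 2 to $J$ with the thresholds as the only noise. By induction, $Jx^t$ has profile $(f_t,w_t)$. For $2T\le t<4T$ and every $\nu$, it follows that
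$$\langle\xi^\nu,x^{t+1}\rangle\simeq\langle\xi^\nu,\psi_{w_t}(f_t)\rangle=m\mathbf 1_{\nu=\mu+t+1}+O(\varepsilon).\tag{12}$$

We claim that $x^{2T}$ is safe at $\mu+2T$ w.o.p. Let $(\hat f_j,\hat w_j)=\mathcal T^j(Jx^{2T},0)$. By Theorem 2 and induction, $\hat f_j$ has profile $(f_{2T+j},\rho_j)$ and $\hat w_j\simeq w_{2T+j}-\rho_j$. Here $\rho_0=w_{2T}$ and, writing $(f,w)=(f_{2T+j},w_{2T+j})$,
$$\rho_{j+1}=\alpha\operatorname{avg}\operatorname{Var}\psi_{w-\rho_j}\big(f_i+\sqrt{\rho_j}Z\big)+\rho_j\big(\operatorname{avg}\psi_w'(f_i)\big)^2 .$$
The induction uses the identity $\mathbb E\psi_{w-\rho}(f_i+\sqrt\rho Z)=\psi_w(f_i)$ and its derivative.

The right-hand side is Lipschitz in $w$, $\rho_j$ and the empirical law of $f$. If $w=v$ and this law is that of $m\zeta+sZ$, it equals $H(s^2+\rho_j)-s^2$. So (8), (11) and Lemma 2(a) give $\rho_{j+1}\le\theta\rho_j+C\varepsilon$, and $\rho_T\le C\varepsilon$. Thus, w.o.p., $(\hat f_T,\hat w_T)$ is within $C\sqrt\varepsilon\le\eta$ of $R^{\mu+3T}$. This proves the claim.

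The claim and (12) fail with probability at most $e^{-c'N}$, uniformly in $x$ and $\mu$. The Markov property and a union bound over $e^{c'N/2}$ successive blocks of length $2T$ prove the theorem, with $C\varepsilon$ in place of $\varepsilon$. ∎

## 4 Application to the storage capacity

Let $\alpha_c(\beta)$ be the supremum of the loads $\alpha$ for which (4) has a fixed point with $m>0$, or $0$ if there is none. This is the phase boundary of [DCS98]. Let
$$\alpha_*=\max_{y>0}\left\{\frac{\operatorname{erf}(y)^2}{2y^2}-\frac2\pi e^{-2y^2}\right\}\approx0.269 .$$

**Theorem 3.** *Assume (A1) and (A2), start from $x^0=\xi^0$, and fix $\varepsilon>0$. The bounds in (a) and (b) hold with probability at least $1-e^{-cN}$, for some $c>0$ and all large $N$.*

*(a) Let $\beta>1$. Then $\alpha_c(\beta)>0$. For all but finitely many $\alpha<\alpha_c(\beta)$,*
$$\langle\xi^t,x^t\rangle\ge m-\varepsilon\qquad\text{for all }t\le e^{cN},$$
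*where $m>0$ is the largest overlap of a fixed point of (4).*

*(b) If $\alpha>\alpha_c(\beta)$, there is $t_0$ independent of $N$ such that*
$$\max_\mu|\langle\xi^\mu,x^t\rangle|\le\varepsilon\qquad\text{for all }t_0\le t\le e^{cN}.$$

*(c) As $\beta\to\infty$, $\alpha_c(\beta)\to\alpha_*$. Each $\alpha<\alpha_*$ is covered by (a) for all large $\beta$, and each $\alpha>\alpha_*$ by (b).*

*Proof.* We verify (A4) and apply Theorem 1.

*Convergence.* For $x>0$ we have $\psi_\tau''(x)<0$, since Gaussian smoothing preserves the sign on $(0,\infty)$ of an odd function. Also $\partial_\tau\psi_\tau=\psi_\tau''/2$. The function
$$\kappa(m,\tau)=\sqrt\tau\,\psi_\tau'(m)=\frac1{\sqrt{2\pi}}\int\psi_0'(y)\,e^{-(y-m)^2/2\tau}\,dy$$
increases in $\tau$ and decreases in $m\ge0$. So (4) preserves the coordinatewise order on $(m,-\tau)$ over $[0,1]\times[\alpha,\alpha+1]$. The starting point $(1,\alpha)$ is the greatest element. Its orbit therefore decreases to the greatest fixed point.

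*Proof of (b).* The limit has $m=0$. The Jacobian there is diagonal, with entries $U<1$ and $\partial_\tau\kappa^2=U^2+\tau U\psi_\tau'''(0)\in[0,U^2]$.

*Proof of (a).* Let $\bar\tau$ solve $\psi'_{\bar\tau}(0)=1$. By concavity, $\psi_\tau(m)=m$ has a positive solution exactly when $\tau<\bar\tau$. This solution $m(\tau)$ is unique, analytic and decreasing, and $U(\tau)=\psi_\tau'(m(\tau))<1$. It gives a fixed point of (4) exactly when
$$\alpha=\mathcal A(\tau):=\tau\big(1-U(\tau)^2\big).$$
The function $\mathcal A$ is positive and vanishes at both ends of $(0,\bar\tau)$. So $\alpha_c=\max\mathcal A$, attained at some $\tau_c<\bar\tau$. Since $\mathcal A$ is analytic and $\mathcal A'(0+)>0$, it has finitely many critical points in $(0,\tau_c]$. We exclude the corresponding values of $\alpha$.

For any other $\alpha<\alpha_c$, the greatest fixed point corresponds to the smallest root of $\mathcal A=\alpha$, and $\mathcal A'>0$ there. In the coordinates $(m,-\tau)$ the Jacobian is the nonnegative matrix
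$$M=\begin{pmatrix}U&-\psi_\tau''(m)/2\\-2\tau U\psi_\tau''(m)&\partial_\tau\kappa^2\end{pmatrix}.$$
Using $m'(\tau)=\psi_\tau''(m)/(2(1-U))$, we find $\det(I-M)=(1-U)\mathcal A'(\tau)>0$. The characteristic polynomial is nonpositive at $U$ and positive at $1$, so the Perron root is less than $1$.

*Proof of (c).* As $\beta\to\infty$, $\psi_\tau(m)\to\operatorname{erf}(m/\sqrt{2\tau})$ with all derivatives, locally uniformly for $\tau>0$. Hence $\bar\tau\to2/\pi$, and $\mathcal A$ converges in $C^1$ on compact subsets of $(0,2/\pi)$. The variable $y=m/\sqrt{2\tau}$ is a smooth decreasing reparametrization of $\tau$, in which the limit is
$$\mathcal A_\infty=\frac{\operatorname{erf}(y)^2}{2y^2}-\frac2\pi e^{-2y^2}=\frac2\pi\left(\iint_{[0,1]^2}e^{-y^2(a^2+b^2)}\,da\,db-e^{-2y^2}\right).$$
Its derivative in $y^2$ has the sign of $2-\iint(a^2+b^2)e^{y^2(2-a^2-b^2)}\,da\,db$, which decreases strictly from $4/3$ to $-\infty$. So the maximum is the only critical point of $\mathcal A_\infty$.

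For $\alpha<\alpha_*$, the smallest root of $\mathcal A_\infty=\alpha$ is therefore simple. All roots of $\mathcal A=\alpha$ satisfy $\tau\ge\alpha$, so for large $\beta$ the smallest one exists and is simple as well. Finally, if $\beta\to\infty$ and $\tau\to2/\pi$, then $m(\tau)\to0$ and $U(\tau)\to1$, so $\mathcal A(\tau)\to0$. Hence $\limsup\alpha_c(\beta)\le\alpha_*$. ∎

## 5 Perspectives

**Zero noise.** Our proof uses the noise to make the network forget its past. At $\beta=\infty$ the mean iteration started from $(Jx,0)$ is the dynamics itself. Whether a full cycle is then recalled for all $\alpha<\alpha_*$ is open.

**Exceptional loads.** We expect $\mathcal A$ to have a single critical point for every $\beta>1$. This would remove the exceptions in Theorem 3(a).

**Arbitrary initial states.** Theorem 3(b) concerns a network started on the sequence. It would be interesting to show that above $\alpha_c(\beta)$ no initial state, even one chosen with knowledge of $J$, leads to lasting recall.

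## Appendix A. Proof of Theorem 2

**Gradients of a smooth iteration.** Each iterate $y^t$ is a Lipschitz function of $\omega$ in the Euclidean norms, with a constant independent of $N$. Let $D_i^t$ and $E_i^t$ be the derivatives of $g_i^t$ in its two arguments, evaluated at $(y_i^t,\omega_i)$. The chain rule gives
$$\nabla y^t=\sum_{a=1}^tAD^{t-1}A\cdots D^{t-a+1}AE^{t-a}.$$
Let $\omega'=\rho\omega+\sqrt{1-\rho^2}\,\tilde\omega$, where $\tilde\omega$ is an independent copy of $\omega$. A prime will denote evaluation at $\omega'$.

Each entry of $\nabla y_i^t\,(\nabla y_i^t)'^\top$ is the $i$-th diagonal entry of a finite sum of words as in (6), without the first factor $E$. The same holds for $\partial y_i^t/\partial\omega_i$, with $b=0$. Since $E$ is arbitrary in (6), we obtain, uniformly in $\omega$ and $\omega'$,
$$\operatorname{avg}\big|\nabla y_i^t\,(\nabla y_i^t)'^\top-\gamma^t\big|\to0,\qquad\operatorname{avg}\big|\partial y_i^t/\partial\omega_i\big|\to0.\tag{13}$$
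Here $\gamma^0=0$ and, omitting the superscript $t$ on $D$ and $E$,
$$\gamma^{t+1}=\alpha\operatorname{avg}\big(E_iE_i'^\top+D_i\gamma^tD_i'^\top\big)+(\operatorname{avg}D_i)\,\gamma^t\,(\operatorname{avg}D_i')^\top .$$
These averages are bounded and $O(N^{-1/2})$-Lipschitz in $(\omega,\tilde\omega)$. So they, and $\gamma^t$, have variance $O(1/N)$.

**Covariances.** For Lipschitz maps $F$ and $G$ we have the Gaussian identity
$$\operatorname{Cov}(F,G)=\int_0^1\mathbb E\big[\nabla F\,(\nabla G)'^\top\big]\,d\rho .\tag{14}$$
With (13), it shows that $\Sigma^t:=\operatorname{avg}\operatorname{Cov}(y_i^t)$ equals $\int_0^1\mathbb E\gamma^t\,d\rho+o(1)$. Applying it also to $x_i=g_i^t(y_i^t,\omega_i)$ and integrating the recursion for $\gamma^t$ gives
$$\Sigma^{t+1}=\alpha\operatorname{avg}\operatorname{Cov}(x_i)+\bar D\,\Sigma^t\bar D^\top+o(1),\qquad\bar D=\mathbb E\operatorname{avg}D_i^t.\tag{15}$$

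**Gaussian approximation.** Let $X_i=(y_i^t-\mathbb Ey_i^t,\omega_i)$, and let $\hat X$ be an independent centered Gaussian with covariance $\operatorname{diag}(\Sigma^t,I)$. By (13) and (14), every $C^1$ Lipschitz map $\Phi$ satisfies
$$\big|\mathbb E[\Phi(X_i)X_i^\top]-\mathbb E[\nabla\Phi(X_i)]\operatorname{diag}(\Sigma^t,I)\big|\le\operatorname{Lip}(\Phi)\,\epsilon_i,\qquad\operatorname{avg}\epsilon_i\to0 .$$
Differentiating $\mathbb E\varphi(\sqrt uX_i+\sqrt{1-u}\hat X)$ in $u$ then gives $|\mathbb E\varphi(X_i)-\mathbb E\varphi(\hat X)|\le C\|\nabla^2\varphi\|_\infty\epsilon_i$. The $X_i$ have uniformly bounded fourth moments, so
$$\operatorname{avg}W_2(X_i,\hat X)^2\to0 .$$

For a uniformly Lipschitz family, this identifies the expectation of the left side of (a). Gaussian concentration then gives (a), because $\|g(y^t,\omega)\|$ is $O(N^{-1/2})$-Lipschitz in $\omega$. The same convergence lets us compute $\mathbb Ex$ and both terms of (15) in the Gaussian model. There, integration by parts gives $\bar D(\Sigma^t)^{1/2}=\Lambda$. This proves (b) for smooth iterations.

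**The general case.** By approximation, (a) holds for any $y$ with a profile and any uniformly Lipschitz family. Let $g$ be tame, with $h$ and $e$ as in Definition 4. Applying (a) to $e$ shows that $\|g(y,\omega)-h(y,\omega)\|^2\le2\varepsilon$ w.o.p., which gives (a) for $g$.

For (b), mollify $h$ so that it has bounded second derivatives, changing it by at most $\varepsilon$ in supremum norm. Choose a smooth iterate $y'$ so close to $y$ that $h(y',\omega)$ is within $\varepsilon$ of $h(y,\omega)$, both w.o.p. and in the Gaussian models. Then $Ah(y',\omega)$ is a smooth iterate, and it approximates $Ag(y,\omega)$ as Definition 4 requires. Changes in the number of columns are handled by padding with zeros. ∎

## Appendix B. Proof of Proposition 1

### B.1 Proof outline and intermediate lemmas

We split a perturbation of the reference into finitely many scalar parameters and a high-dimensional remainder. The parameters obey a finite-dimensional recursion, which is stable by (A4). The remainder is multiplied by a product of random matrices, which we must bound in operator norm. The bounds must also survive large changes on a few sites, because a perturbation that is small in $\|\cdot\|$ need not be small entrywise.

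**Lemma 3.** *There are $\ell_0\ge1$ and $\delta_0>0$ such that, for every fixed $W$, w.o.p. the matrix $A=J_W$ satisfies*
$$\Big\|\prod_{j=1}^{\ell_0}A(U+\Delta_j)\Big\|_{op}\le\frac12\quad\text{for all diagonal }\Delta_j\text{ with }\|\Delta_j\|_{op}\le3\beta,\ \operatorname{tr}\Delta_j^2\le\delta_0.\tag{16}$$

This is proved in Appendix C. When $m>0$, take $z_t$ as in (10), put $D_t=\operatorname{diag}\psi'(m\xi^{t+1}+z_t)$, and let $\Pi_t$ be the orthogonal projection onto $z_t^\perp$.

**Lemma 4.** *Let $m>0$. There are $\ell\ge1$ and $\delta>0$, independent of $k$ and $n$, with the following property. For fixed $t\ge0$ with $n>k+t+\ell+1$, w.o.p.*
$$\Big\|\prod_{j=t}^{t+\ell-1}\Pi_{j+1}J_W\tilde D_j\Big\|_{op}\le\frac12$$
*for all diagonal $\tilde D_j$ with entries in $[0,\beta]$ and $\operatorname{tr}(\tilde D_j-D_j)^2\le\delta$.*

### B.2 Proof of the proposition

We write $C_L$ for constants that may depend on $L$, but not on $k$ or $n$. It suffices to find $L$ and $\eta$, independent of $k$, such that for every small $\varepsilon'>0$, w.o.p.,
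$$\operatorname{dist}\big(\mathcal T^Lp,(F_L^0,v)\big)\le\tfrac12d_0+C_L\varepsilon'\qquad\text{whenever }d_0:=\operatorname{dist}(p,R^0)\le\eta.\tag{17}$$
Indeed, (17) then holds at all labels simultaneously. By Lemma 2(b), we may replace $(F_L^\mu,v)$ by $R^{\mu+L}$ at a cost $C\theta^k$. For large $k$ and small $\varepsilon'$ the bound can be iterated indefinitely. Times between multiples of $L$ are covered by the Lipschitz property of $\mathcal T$ and Lemma 2(a),(b).

Below, $\eta$ is small in terms of $L$. Write $(f_t,w_t)=\mathcal T^tp$ and $a_t=\psi_{w_t}(f_t)$.

**The case $m=0$.** Here $R^0=(0,\tau)$ is a fixed point of $\mathcal T$. We have $f_{t+1}=J(U+\Delta_t)f_t$, where $\Delta_t$ is diagonal with entries $\psi_{w_t}(f_{t,i})/f_{t,i}-U$. For $t\le L$ we have $\operatorname{tr}\Delta_t^2\le C_L\eta^2\le\delta_0$, so Lemma 3 gives $\|f_t\|\le C\theta^td_0$. By (A4),
$$|w_{t+1}-\tau|\le\theta|w_t-\tau|+C\|f_t\| .$$
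This gives (17) for large $L$. From now on $m>0$.

**Step 1: choice of the window.** We have $\sum_\mu\langle\xi^\mu,a_t\rangle^2\le K$ for each $t$. So among any $\lceil LK/\varepsilon'^2\rceil$ consecutive integers $n>k+L+1$, one satisfies
$$|\langle\xi^n,a_t\rangle|\le\varepsilon',\qquad|\langle\xi^{-n-1},a_t\rangle|\le\varepsilon'\qquad(t<L).$$
Take $W=[-n,n]$. The choice of $n$ depends on $p$, but it ranges over a fixed finite set, and the events below hold for all these $n$ at once.

**Step 2: coordinates.** For a parameter $\pi=(b,\sigma,w)$ with $b\in\mathbb R^W$, and a vector $u$ with $\|u\|=1$, let
$$X(\pi,u)=\sum_{\mu\in W}b^\mu\xi^\mu+\sigma u,\qquad a=\psi_w(X(\pi,u)),\qquad\Psi(\pi,u)=\frac{J_Wa}{\|J_Wa\|}.$$
Define $\Theta(\pi,u)=(b',\sigma',w')$ as follows. Put $b'^{\mu+1}=\langle\xi^\mu,a\rangle$ for $-n\le\mu<n$, and $b'^{-n}=0$. Put $\sigma'=\|J_Wa\|$, and let $w'$ be the second component of $\mathcal T(X(\pi,u),w)$.

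We give the trajectory the coordinates $\pi_t=(b_t,\sigma_t,w_t)$ and $u_t$, defined by
$$b_0=me_1,\quad\sigma_0u_0=f_0-m\xi^1,\qquad b_{t+1}^{\mu+1}=\langle\xi^\mu,a_t\rangle,\quad b_{t+1}^{-n}=0,\quad\sigma_{t+1}u_{t+1}=J_Wa_t,$$
where $(e_\mu)$ is the standard basis of $\mathbb R^W$. By Step 1,
$$f_t=X(\pi_t,u_t)+O(\varepsilon'),\qquad(\pi_{t+1},u_{t+1})=(\Theta,\Psi)(\pi_t,u_t)+O(\varepsilon').$$
By Lemma 2(a), the reference values $\pi_t^*=(me_{t+1},s,v)$ and $u_t^*=z_t/\|z_t\|$ satisfy the same recursion w.o.p. Near them, $\Theta$ and $\Psi$ are $C$-Lipschitz, since $\|\Xi\|_{op}^2\le KN$.

**Step 3: the remainder.** Define $\tilde u_0=u_0^*$ and $\tilde u_{t+1}=\Psi(\pi_t,\tilde u_t)$. This sequence uses the true parameters but starts from the reference. For $t\le L$, each of $\pi_t,u_t,\tilde u_t$ is within $C_L(d_0+\varepsilon')$ of its reference value. Write $\mathrm{err}$ for terms bounded by $C_L(d_0^2+\varepsilon')$.

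The derivative of $y\mapsto y/\|y\|$ at $z_{t+1}$ is $\Pi_{t+1}/\|z_{t+1}\|$. So for $u'\in\{\tilde u_t,u_t^*\}$,
$$\Psi(\pi_t,u_t)-\Psi(\pi_t,u')=\Pi_{t+1}J_W\tilde D_t\,(u_t-u')+\mathrm{err},$$
where $\tilde D_t$ is a diagonal matrix of difference quotients of $\psi_{w_t}$. Its entries lie in $[0,\beta]$, and $\operatorname{tr}(\tilde D_t-D_t)^2\le C_L(\eta+\varepsilon')^2\le\delta$. Lemma 4 yields
$$\begin{aligned}\|u_t-\tilde u_t\|&\le C\theta^td_0+\mathrm{err},\\ \|u_t-u_t^*\|&\le C\theta^td_0+C\sum_{j<t}\theta^{t-j}|\pi_j-\pi_j^*|+\mathrm{err}.\end{aligned}\tag{18}$$

**Step 4: the parameters.** Suppose first that $\tilde u_t$ is built from a deterministic parameter sequence near $(\pi_t^*)$. By Theorem 2 it has profile $(0,1)$, and $\Theta(\pi_t,\tilde u_t)\simeq\mathcal F(\pi_t)$. Here $\mathcal F(b,\sigma,w)=(b',\sigma',w')$ is given by
$$\begin{gathered}b'^{\mu+1}=\mathbb E[\zeta_\mu\psi_w(Y)],\qquad\sigma'^2=\alpha\,\mathbb E\psi_w(Y)^2+\sigma^2\big(\mathbb E\psi_w'(Y)\big)^2,\\ w'=\alpha\big(1-\mathbb E\psi_w(Y)^2\big)+w\big(\mathbb E\psi_w'(Y)\big)^2,\end{gathered}$$
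with $Y=\sum_\mu b^\mu\zeta_\mu+\sigma Z$ for independent uniform signs $\zeta_\mu$. The parameter sequences range over a compact set of fixed dimension, and the dependence on them is Lipschitz. A finite net therefore makes the statement simultaneous in all of them, and it applies to the actual sequence. With (18), this gives
$$|\pi_{t+1}-\mathcal F(\pi_t)|\le C\theta^td_0+\mathrm{err}.$$

We have $\mathcal F(\pi_t^*)=\pi_{t+1}^*$. By Khintchine's inequality, the second derivative of $\mathcal F$ near $\pi_t^*$ is bounded independently of $n$. The output $b'^{\mu+1}$ is odd in $b^\mu$, and all other outputs are even in $b^\mu$. So the derivative at $\pi_t^*$ splits into two blocks:

- On the coordinates $b^\mu$ with $\mu\ne t+1$, it is $U$ times a truncated shift, and $U<1$.
- In the coordinates $(b^{t+1},\sigma^2+w,\sigma^2)$, it is block triangular. Its diagonal blocks are the Jacobian of (4) and $H'(s^2)$, so its spectral radius is less than $1$ by (A4) and (9).

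It follows that $|\pi_t-\pi_t^*|\le C(1+t)\theta^td_0+\mathrm{err}$. By (18), the left side of (17) is at most
$$C(1+L)^2\theta^Ld_0+C_L(d_0^2+\varepsilon').$$
Choose $L$ large and then $\eta$ small. ∎

### B.3 Proof of Lemma 4

We first show that one block of steps halves a given vector, except with exponentially small probability. Repeating this over many blocks makes the failure probability small enough for a union bound over all vectors.

**Good starting points.** Put $c_0=s^2$, and define
$$\chi_t(x)=\mathbb E\,\psi\big(m\zeta+x+\sqrt{s^2-c_t}\,Z\big),\qquad c_{t+1}=\alpha\,\mathbb E\chi_t(\sqrt{c_t}Z)^2+U^2c_t .$$
As a function of $c_t$, the last expression is a power series with nonnegative coefficients. It vanishes at $0$ because $\chi_t$ is odd. At $s^2$ it is strictly less than $s^2$, by (9) and Jensen's inequality in $\zeta$. Hence $c_t\le\theta^ts^2$.

Given $A$ and a block length $\ell_1$, call a vector $z$ *$\delta$-good* if the sequence $\bar z_0=z$, $\bar z_{t+1}=A\chi_t(\bar z_t)$ has empirical law within $\delta$ of $N(0,c_t)$ in $W_2$ for all $t\le\ell_1$. By Theorem 2, a vector with profile $(0,s^2)$ is $\delta$-good w.o.p.

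**Lemma 5.** *There are $\ell_1\ge1$ and $\delta_1,c>0$ with the following property. Let $N\ge1/\delta_1$, and fix deterministic data as follows:*

- *a matrix $A$ with $\|A\|_{op}\le K$ that satisfies (16), and satisfies (6) with error at most $\delta_1$ for $a,b\le1/\delta_1$;*
- *a $\delta_1$-good vector $z_0$ and an arbitrary vector $\phi$;*
- *diagonal matrices $E_t$ with entries in $[-\beta,\beta]$, at most $\delta_1N$ of which are nonzero.*

*Generate $z_t,D_t,\Pi_t$ from $z_0$ and independent patterns as in (10), with $A$ in place of $J_W$. Then*
$$\mathbb P\Big(\Big\|\prod_{t=0}^{\ell_1-1}\Pi_{t+1}A(D_t+E_t)\,\phi\Big\|>\tfrac12\|\phi\|\Big)\le e^{-cN}.$$

*Proof.* We fix $\ell_1$ at the end. If no $\delta_1$ and $c$ work, there is a sequence of data with $\delta_1\to0$ and $\|\phi\|=1$ for which the event $\Omega_N$ in the statement has probability $e^{-o(N)}$. The matrices then form a regular sequence. By Theorem 2 and goodness, $z_t$ has profile $(\bar z_t,s^2-c_t)$.

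We construct vectors $\phi_t$, starting with $\phi_0=\phi$, that are $\simeq$ the partial products on $\Omega_N$, and such that $(z_t,\phi_t)$ has a profile. Along the way we pass to subsequences and shrink $\Omega_N$, keeping its probability $e^{-o(N)}$. Let $\bar\phi_t$ and $\nu_t$ be the mean and the variance in the profile of $\phi_t$, and let $r_t=\|\bar\phi_t\|$. Terms tending to zero with $N$ are omitted.

*Construction.* By the Kadec–Pełczyński subsequence splitting lemma, there is a set $B$ of $o(N)$ sites outside which the $\bar\phi_{t,i}^2$ are uniformly integrable. Enlarge $B$ to contain the support of $E_t$. Round the entries of $D_t+E_t$ on $B$ to a grid whose mesh tends to zero slowly. There are $e^{o(N)}$ possible outcomes, so after shrinking $\Omega_N$ these entries are within $o(1)$ of deterministic numbers $d_i$.

For $i\notin B$ let $d_i=\psi'(m\xi_i^{t+1}+z_{t,i})$. Set $x_i=d_i\phi_{t,i}$. This family is tame: it is linear on $B$, and outside $B$ we may truncate $\phi_{t,i}$ by uniform integrability. Put
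$$\phi_{t+1}=\Pi_{t+1}Ax\simeq Ax-\lambda z_{t+1},$$
where $\lambda$ is deterministic by Theorem 2(a). Then $(z_{t+1},\phi_{t+1})$ has a profile by Theorem 2(b).

*The Gaussian model.* Write
$$z_{t,i}=\bar z_{t,i}+\sqrt{s^2-c_t}\,Z,\qquad\phi_{t,i}=\bar\phi_{t,i}+\gamma Z+\gamma'Z',\qquad\gamma^2+\gamma'^2=\nu_t .$$
For $t=0$ we have $\gamma=0$. For $t\ge1$, the orthogonality of $\phi_t$ and $z_t$ gives $\gamma\sqrt{s^2-c_t}=-\langle\bar\phi_t,\bar z_t\rangle$. So $|\gamma|\le C\sqrt{c_t}\,r_t$ in both cases. Now
$$x_i=d_i(\bar\phi_{t,i}+\gamma Z)+\gamma'd_iZ' .$$
The first term has mean square $O(r_t^2)$ on average over $i$. The second is odd in $Z'$, so it contributes neither to the mean of $Ax$ nor to its covariance with $z_{t+1}$. Hence $|\lambda|\le Cr_t$.

*The mean.* It follows that
$$\bar\phi_{t+1}=A(U+\Delta_t)\bar\phi_t+O(\sqrt{c_t}\,r_t),\qquad\Delta_t=\operatorname{diag}(\mathbb Ed_i-U).$$
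Outside $B$ we have $\mathbb Ed_i=\chi_t'(\bar z_{t,i})$, while $U=\mathbb E\chi_t'(\sqrt{c_t}Z)$. So $\operatorname{tr}\Delta_t^2\le Cc_t$, and also $\|\Delta_t\|_{op}\le3\beta$. Since $c_t$ decays geometrically, (16) gives $r_{t+\ell_0}\le\frac34r_t$ once $t$ exceeds a constant. Thus $r_t\le C\theta^t$.

*The variance.* Projection does not increase the norm, so
$$\nu_{t+1}\le\gamma'^2\big(\alpha\operatorname{avg}\mathbb Ed_i^2+(\operatorname{avg}\mathbb Ed_i)^2\big)+Cr_t^2\le H'(s^2)\,\nu_t+Cr_t^2 .$$
The last step uses goodness and (9).

All these constants are independent of $\ell_1$. For $\ell_1$ large we get $\|\phi_{\ell_1}\|^2\simeq r_{\ell_1}^2+\nu_{\ell_1}\le1/8$. This contradicts $\mathbb P(\Omega_N)=e^{-o(N)}$. ∎

*Proof of Lemma 4.* Condition on the patterns outside $W$. W.o.p. $A=J_W$ meets the conditions of Lemma 5. Split $\ell=Q\ell_1$ steps into $Q$ blocks. Fix $\phi$ and sparse matrices $E_j$ as in Lemma 5, and say that a block *fails* if it does not halve the norm of the current vector.

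Each block multiplies norms by at most a constant. So there is $\rho>0$ such that, if at most $\rho Q$ blocks fail, the norm is multiplied by at most $(3/4)^Q$ overall. The patterns that drive a block are independent of the vectors at its start. By Lemma 5, the probability that more than $\rho Q$ blocks start at a good $z$ and fail is at most $2^Qe^{-c\rho QN}$. Choose $Q$ with $c\rho Q\ge3$ and $(3/4)^Q\le1/8$.

Let $\phi$ range over a $\frac12$-net of the sphere, of size at most $5^N$. Let each $E_j$ range over the diagonal matrices with at most $\sqrt\delta N$ nonzero entries, all in $\delta^{1/4}\mathbb Z\cap[-\beta,\beta]$. For small $\delta$ there are at most $e^N$ such tuples. All $Q$ starting points are good w.o.p., and this event does not involve $\phi$ or the $E_j$. A union bound shows that, w.o.p., all the products $\prod_j\Pi_{j+1}A(D_j+E_j)$ have norm at most $1/4$.

Finally, each admissible $\tilde D_j$ is within $\delta^{1/4}$ of some $D_j+E_j$ in operator norm. Decreasing $\delta$ gives the bound $1/2$. ∎

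## Appendix C. Random matrix lemmas

Let $\hat J$ be the matrix (1) with standard Gaussian patterns. We view $\Xi$ as the off-diagonal block of a Wigner matrix of size $N+P$. Then $J$ is a polynomial in that matrix, the projection onto the first $N$ coordinates, and $0\oplus S$. The two deterministic matrices converge in moments and in norm, since the eigenvalues of $S$ are the $P$-th roots of unity. We use two known results.

**Moments.** Wigner matrices with bounded moments are asymptotically free from bounded deterministic matrices [AGZ10, Theorem 5.4.5]. This gives the moment formula of compound Wishart matrices. Write $J^+=J$ and $J^-=J^\top$. For signs $e_j$ and bounded deterministic diagonal matrices $B_j$,
$$\mathbb E\operatorname{tr}\big(J^{e_1}B_1\cdots J^{e_r}B_r\big)=\sum_\pi\alpha^{|\pi|}\prod_{V\in\pi^c}\operatorname{tr}\prod_{j\in V}B_j+o(1).\tag{19}$$
The sum runs over the non-crossing partitions $\pi$ in which the signs of each block add up to zero, and $\pi^c$ is the Kreweras complement. The restriction comes from $\operatorname{Tr}S^j=0$ for $0<|j|<P$. The formula also holds for $\hat J$. A subsequence argument makes it uniform in the $B_j$.

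**Norms.** Suppose a family of deterministic matrices converges strongly, meaning that the normalized traces and operator norms of all polynomials converge to those of a family in a $C^*$-algebra with a faithful trace. Then, almost surely, the same holds after adding a GOE matrix, whose limit is a free semicircular element [FSW21]. So the limit of $\|\hat J^j\|_{op}$ is determined by the limiting moments (19).

*Proof of Lemma 1.* The norm bound follows from $\|\Xi\|_{op}/\sqrt N\to1+\sqrt\alpha$ and Talagrand's inequality for convex Lipschitz functions of independent signs. Since $J-J_W$ has bounded rank, it remains to prove (6) for $J$.

In (6) the signs are $a$ pluses followed by $b$ minuses. Admissible partitions exist only if $a=b$. Their blocks all straddle the center, so they are nested, and each consists of consecutive factors $J$ and the mirror factors $J^\top$. At each level $j$, either a new block starts, which contributes $\alpha\operatorname{tr}(D_jD_j')$, or the block continues, which contributes $\operatorname{tr}D_j\operatorname{tr}D_j'$. So (6) holds in expectation.

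Let $F(X)$ be the trace in (6), as a function of $X=\Xi/\sqrt N$. On the convex set $\{\|X\|_{op}^2\le K\}$, and for the Frobenius norm, its gradient is $O(N^{-1/2})$ and its Hessian is $O(N^{-1})$. So $F(X)+C|X|^2/N$ is convex and $O(N^{-1/2})$-Lipschitz there. Extend it to all matrices with the same properties.

The added term is constant on sign matrices, and the extension is $O(N^{-1})$-Lipschitz in $\Xi$. By Talagrand's inequality, it deviates from its mean by $\varepsilon$ with probability at most $Ce^{-c\varepsilon^2N^2}$. The extension changes the mean by $o(1)$, since the norm bound holds w.o.p. A union bound over a net of $e^{O(N)}$ tuples of diagonal matrices finishes the proof. ∎

**Lemma 6.** *Fix $j\ge1$ and $W$.*

*(a) W.o.p., $\|J_W^j\|_{op}\le2(j+1)^2(1+\alpha)^{j/2}$.*

*(b) For each $\varepsilon>0$ there is $\delta>0$, independent of $W$, such that w.o.p. every submatrix of $J_W^j$ with at most $\delta N$ rows and $\delta N$ columns has operator norm at most $\varepsilon$.*

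*Proof.* We first bound the limit of $\|\hat J^j\|_{op}$, by a Haagerup-type argument. Consider the full Fock space over $L^2$ of the unit circle, with the uniform measure of mass $\alpha$. Let $l(f)$ be the left creation operator, and let $\Lambda$ multiply the first tensor factor by $z$. The operator
$$\mathsf J=l(z)+\Lambda+l(\bar z)^*$$
has free cumulants $\alpha\mathbf 1\{\sum e_i=0\}$ [NS06, Lecture 13]. It therefore has the limiting moments (19), and $\lim\|\hat J^j\|_{op}\le\|\mathsf J^j\|$.

We have $\Lambda l(f)=l(zf)$ and $l(\bar z)^*l(z^r)=0$ for $r\ge1$. So every word in which an annihilator stands to the left of a creator vanishes. This leaves
$$\mathsf J^j=\sum_{a+r+b=j}C_a\Lambda^r\bar C_b^*,\qquad C_a=\sum_{r_1+\dots+r_p=a}l(z^{r_1})\cdots l(z^{r_p}),$$
where the second sum is over compositions of $a$, $C_0=I$, and $\bar C_b$ is defined with $\bar z$. Distinct compositions have orthogonal ranges, so $\|C_a\|^2=\|\bar C_a\|^2=\alpha(1+\alpha)^{a-1}$ for $a\ge1$. Hence $\|\mathsf J^j\|\le(j+1)^2(1+\alpha)^{j/2}$.

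We now pass to sign patterns. The entries of $J_W^j$ are polynomials in $\Xi$ with nonnegative coefficients, and each moment of a sign is at most the corresponding Gaussian moment. So for even $p$ and Euclidean unit vectors $x,y$,
$$\mathbb E\|J_W^j\|_{op}^p\le N\,\mathbb E\|\hat J^j\|_{op}^p,\qquad\mathbb E(x^\top J_W^jy)^p\le\mathbb E(x_+^\top\hat J^jy_+)^p,$$
where $x_+,y_+$ are the vectors of absolute values. The first inequality is obtained through the trace of the $(p/2)$-th power of $J_W^j(J_W^j)^\top$.

Take $p\sim\gamma N$ with $\gamma$ small, and let $F$ be $\|\hat J^j\|_{op}$ or $x_+^\top\hat J^jy_+$. The Gaussian inequality $\|F-\mathbb EF\|_{L^p}\le C\sqrt p\,\|\nabla F\|_{L^p}$ gives $\|F-\mathbb EF\|_{L^p}\le C_j\sqrt\gamma$. Markov's inequality then proves (a).

For (b), rotational invariance and (19) give $\mathbb E\,x_+^\top\hat J^jy_+=(x_+\cdot y_+)\,\mathbb E\operatorname{tr}\hat J^j\to0$. So $\mathbb P(|x^\top J_W^jy|>\varepsilon/2)\le e^{-cN}$, uniformly in $x$ and $y$. Nets of the $\delta N$-sparse unit vectors have size $e^{O(\delta\log(1/\delta))N}$, and a union bound concludes. ∎

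*Proof of Lemma 3.* Expand the product in (16). By Lemma 6(a), the terms with at most one factor $\Delta_j$ have total norm at most
$$C\,\ell_0^5\big(U\sqrt{1+\alpha}\big)^{\ell_0-1}.$$
By (7) this is at most $1/4$ for large $\ell_0$.

Every other term contains a factor $\Delta A^r\Delta'$ with $1\le r\le\ell_0$. Each $\Delta$ is the sum of a matrix of norm at most $\delta_0^{1/4}$ and a matrix supported on at most $\sqrt{\delta_0}N$ sites. By Lemma 6(b), these terms add up to at most $1/4$ when $\delta_0$ is small. ∎
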